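# Polynomial maps between spheres: Wood's bound is sharp and every degree occurs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1968 Wood proved that every real polynomial map $S^n\to S^m$ is constant if a power of $2$ lies in the interval $(m,n]$. We prove the converse, whose first open case was $S^{48}\to S^{47}$. Over any field of characteristic different from $2$, and for $n,m\ge 2$, the existence of a nonconstant map is decided by the quadrics at infinity. We also construct polynomial self-maps of even-dimensional spheres of every even degree, and show that polynomial maps are dense in $C^\infty(S^n,S^n)$ for all $n\ge2$.

## 1. Introduction

A *polynomial map* $S^n\to S^m$ is the restriction of a real polynomial map $\mathbb R^{n+1}\to\mathbb R^{m+1}$ that takes the unit sphere to the unit sphere. Write $\nu(n)$ for the largest power of $2$ not exceeding $n$.

### Previous results

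The study of these maps goes back to Baum [Ba] and Wood [W]. Two basic questions remained open.

**Existence.** Let $q(n)$ be the least $m$ for which there is a nonconstant polynomial map $S^n\to S^m$. Wood proved that $q(n)\ge\nu(n)$. Upper bounds come from quadratic maps, whose existence problem was solved by Yiu [Y], and from their composites. These give $q(n)=\nu(n)$ for $n\le47$. It was not known whether there is a nonconstant polynomial map $S^{48}\to S^{47}$. See Totaro [To] and Cekić–Lefeuvre [CL, §2.1]; the latter write that the general determination of $q(n)$ "seems out of reach for the moment".

**Degrees.** For odd $n$, Wood realized every Brouwer degree by a polynomial map $S^n\to S^n$. For even $n$, Turiel [Tu] realized every odd degree. Their maps are homogeneous, and a homogeneous self-map of an even-dimensional sphere cannot have nonzero even degree. To my knowledge, no polynomial example of nonzero even degree was known on any even-dimensional sphere, including $S^2$.

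More is known for larger classes of maps. Bochnak and Kucharz [BK] proved that regular maps, in which denominators without real zeros are allowed, are dense in $C^\infty(S^n,S^n)$. Asok, Bachmann and Hopkins [ABH] announce that every element of $\pi_n(S^m)$ is represented by a polynomial map between the *complex* quadrics. Neither result produces real polynomial maps.

### New results

**Theorem 1.** *Let $n,m\ge1$. A nonconstant polynomial map $S^n\to S^m$ exists if and only if $m\ge\nu(n)$. It can then be chosen with rational coefficients. Thus $q(n)=\nu(n)$ for all $n$.*

For example, there is a nonconstant polynomial map $S^{63}\to S^{32}$. Theorem 1 also evaluates the rank bounds in the isospectrality and ergodicity theorems of [CL], which are stated in terms of $q(n)$.

For a field $k$, let $S^n_k$ be the affine quadric $x_0^2+\dots+x_n^2=1$. Its *quadric at infinity* $Q^\infty_n\subset\mathbb P^n_k$ is given by $x_0^2+\dots+x_n^2=0$. The *level* $s(k)\le\infty$ is the least number of squares in $k$ with sum $-1$.

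**Theorem 2.** *Let $\operatorname{char}k\ne2$ and $n,m\ge2$. The following are equivalent.*

1. *There is a nonconstant $k$-morphism $S^n_k\to S^m_k$.*
2. *There is a rational map $Q^\infty_n\dashrightarrow Q^\infty_m$ over $k$.*
3. *$m\ge\min\{s(k),\nu(n)\}$.*

**Theorem 3.** *Let $n\ge2$ and $d\ne0$ be even. There is a polynomial map $S^n\to S^n$ of Brouwer degree $d$ and algebraic degree at most $2|d|$. Hence, for every $n\ge 1$, every continuous map $S^n\to S^n$ is homotopic to a polynomial map.*

**Theorem 4.** *Let $n\ge2$ and $m\ge\nu(n)$. A continuous (respectively smooth) map $S^n\to S^m$ is a $C^0$ (respectively $C^\infty$) limit of polynomial maps if and only if it is homotopic to a polynomial map. In particular, polynomial maps are dense in $C^\infty(S^n,S^m)$ whenever $m\ge n\ge2$.*

By Wood's theorem, the hypothesis $m\ge\nu(n)$ in Theorem 4 cannot be weakened. We do not determine which nonzero classes in $\pi_n(S^m)$ are polynomial when $n>m\ge\nu(n)$.

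### Method and credit

A related question is treated by Ananyevskiy and Levine [AL], who decide when $S^n_k$ has a nowhere vanishing vector field. They reduce that question to the arithmetic of the quadric at infinity. Since a sum of $n+1$ squares is a Pfister neighbor, they can then replace it by the Pfister form containing it.

Like them, we look at the quadric at infinity. We replace $S^n$ by the sphere $S^{2N-1}$ of the Pfister form, where $N=\nu(n)$. Pfister's identity exhibits the isotropy of the target form at infinity. This gives many rational maps with bounded denominators (Lemma 9), and it remains to remove their poles in the affine part.

The Chow–Witt Euler class used in [AL] detects nowhere vanishing sections, not sections of length one, so we do not use it. We remove the poles with a commutator, in the spirit of the Quillen–Suslin localization method. Theorem 3 is proved by combing the sphere with a polynomial vector field of prescribed length and prescribed local index.

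Completing a one-variable polynomial to a unit vector by means of sums of squares is a familiar device; compare [Tu] and the Fejér–Riesz arguments of quantum signal processing. The Lie algebra argument in §5 is modelled on the proof that polynomial loops are dense in a loop group [PS, §3.5].

## 2. Polynomial maps from $S^{2N-1}$ to $SO(N+1)$

### Notation

Let $(K,\ell)$ be either $(\mathbb R,2)$ or $(\mathbb Q,8)$. The second case is needed only to obtain rational coefficients.

For $a\in K^\ell$, let $L(a)$ be the matrix of left multiplication by $a$ in the complex numbers, respectively the octonions. It is linear in $a$ and satisfies $L(a)^{\mathsf T}L(a)=|a|^2I$. Throughout, $|a|^2$ means $\sum a_i^2$.

Every $r\in K[T]$ that is positive on $\mathbb R$ is a sum of $\ell$ squares in $K[T]$. This is elementary for $\mathbb R$ and is Landau's theorem [La] for $\mathbb Q$. Applying $L$, we obtain an $\ell\times\ell$ matrix $C_r$ over $K[T]$ with

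$$C_r^{\mathsf T}C_r=r\,I.$$

We let $C_r$ act block by block on vectors whose length is a multiple of $\ell$.

Fix a power of two $N\ge\ell$. Let $x,y$ be $N$-tuples of variables, and put

$$R=K[x,y]/(|x|^2+|y|^2-1),\qquad \tau=|x|^2.$$

The ring $R$ is a domain containing $K[x]$; let $E$ be its fraction field. A nonzero element of $E$ is defined and nonzero on a dense open subset of the real sphere $S^{2N-1}$. Write $f\mapsto f^*$ for the involution of $E$ induced by $(x,y)\mapsto(-x,-y)$, applied entrywise to vectors and matrices.

For a ring $B$, put $G(B)=SO_{N+1}(B)$. For $b\in B$, let $G(B,b)$ be the subgroup of matrices congruent to $I$ modulo $bB$. We write $E^{N+1}=Ee\oplus E^N$, where $e$ is the first standard basis vector. If $|v|^2\neq0$, then

$$\rho_v=I-2vv^{\mathsf T}/|v|^2$$

is the reflection along $v$.

The goal of this section is the following.

**Proposition 5.** *There is $g\in G(R)$ with $g^*\ne g$.*

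Such a $g$ is in particular nonconstant. The stronger conclusion is used in §5.

### Commutators

Write $[g,h]=ghg^{-1}h^{-1}$. For orthogonal matrices,

$$[g,h]-I=\big((g-I)(h-I)-(h-I)(g-I)\big)\,g^{\mathsf T}h^{\mathsf T}.\tag{1}$$

**Lemma 6.**

(a) *If $g\in G(B,b)$ and $h\in G(B,b')$, then $[g,h]\in G(B,bb')$.*

(b) *Let $\phi,\psi\in R$ be nonzero. Suppose that $\lambda,\gamma\in G(E)$ have the form*

$$\lambda=I+\frac{\psi^2}{\phi}U,\qquad \gamma=I+\frac{\phi^2}{\psi}V,$$

*where $U,V$ have entries in $R$. Then $[\lambda,\gamma]\in G(R)$.*

(c) *If $g,h\in G(E)$ are both different from $I$, there is $c\in G(\mathbb Q)$ such that $cgc^{-1}$ does not commute with $h$.*

*Proof.* Part (a) follows from (1). In the situation of (b), formula (1) gives

$$[\lambda,\gamma]=I+(UV-VU)(\phi\lambda)^{\mathsf T}(\psi\gamma)^{\mathsf T},$$

and $\phi\lambda$ and $\psi\gamma$ have entries in $R$.

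For (c), evaluate at a real point where $g$ and $h$ are both defined and different from $I$. This reduces us to $g,h\in G(\mathbb R)$. The subgroup $G(\mathbb Q)$ is dense in $G(\mathbb R)$, because every orthogonal matrix is a product of reflections and each reflection is a limit of rational ones.

If (c) failed, $h$ would therefore commute with every conjugate of $g$, and so with the closed normal subgroup they generate. Since $N+1\ge3$ is odd, $G(\mathbb R)$ is a connected simple Lie group with trivial centre. That normal subgroup is thus all of $G(\mathbb R)$, which forces $h=I$. ∎

### Pfister's identity and its denominators

For $J\subset\{1,\dots,N\}$, let $x_J=(x_i)_{i\in J}$. Call $|x_J|^2$ a *partial norm* if $J$ is nonempty and proper and its cardinality is divisible by $\ell$. The next lemma is Pfister's construction [Pf], with its denominators recorded.

**Lemma 7.** *There is an $N\times N$ matrix $M$ over $K(x)$ such that $M^{\mathsf T}M=\tau I$ and $M^*=-M$, and such that $DM$ has entries in $K[x]$ for some product $D$ of partial norms (possibly $D=1$).*

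*Proof.* For $N=\ell$, take $M=L(x)$. For larger $N$, split $x=(x',x'')$ into halves. Let $A$ and $A'$ be the matrices already constructed for $x'$ and $x''$ respectively, and put $\alpha=|x'|^2$ and $\beta=|x''|^2$. Set

$$M=\begin{pmatrix}A&A'\\-A'^{\mathsf T}&\beta^{-1}A'^{\mathsf T}A^{\mathsf T}A'\end{pmatrix}.$$

We have $AA^{\mathsf T}=A^{\mathsf T}A=\alpha I$ and $A'A'^{\mathsf T}=A'^{\mathsf T}A'=\beta I$. Block multiplication gives $MM^{\mathsf T}=(\alpha+\beta)I$, and hence $M^{\mathsf T}M=\tau I$. The assertions about parity and denominators follow by induction. ∎

Fix $M$ and $D$. We now construct two rational maps to $G$. Each will be congruent to $I$, to high order, along the poles of the other.

**Lemma 8.** *Let $B=K[x,\tau^{-1},(1+\tau)^{-1}]\subset E$. There is $\gamma\in G(B,D^4)$ with $\gamma^*\ne\gamma$.*

*Proof.* Call $b\in B$ *good* if $G(B,b)\ne\{I\}$. Clearly $1$ is good. The groups $G(B,b)$ are normalized by $G(\mathbb Q)$, so Lemma 6(a,c) shows that a product of good elements is good.

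We claim that every partial norm $|x_J|^2$ is good. Order the coordinates so that $x=(x_J,x_{J^c})$. Put $\sigma=|x_J|^2/\tau$ and $r=1+T+T^2$, and define

$$w_\pm=\big(\pm\sigma x_J,\ C_r(\sigma)\,x_{J^c}\big)\in B^N\subset B^{N+1}.$$

Then

$$|w_\pm|^2=\sigma^3\tau+(1+\sigma+\sigma^2)(1-\sigma)\tau=\tau,$$

which is a unit of $B$. Since $w_+\equiv w_-$ modulo $|x_J|^2B$, the product $\rho_{w_+}\rho_{w_-}$ lies in $G(B,|x_J|^2)$. It is not $I$, because $w_+$ and $w_-$ are linearly independent over $E$. This proves the claim.

Hence there is $\gamma_0\ne I$ in $G(B,D^4)$. If $\gamma_0^*\ne\gamma_0$, we are done.

Otherwise, let $\kappa=\rho_{e+x}$. Its entries lie in $B$, because $|e+x|^2=1+\tau$. Also $\kappa\kappa^*=\rho_{e+x}\rho_{e-x}\ne I$. By Lemma 6(c), after conjugating $\gamma_0$ by a constant we may assume that it does not commute with $\kappa\kappa^*$. Then $\gamma=\kappa\gamma_0\kappa$ lies in $G(B,D^4)$ and differs from $\gamma^*=\kappa^*\gamma_0\kappa^*$. ∎

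In the next lemma it is essential that the denominator $D^2$ does not depend on $h$.

**Lemma 9.** *For every nonzero $h\in K[T]$, there is $\lambda\in G(E)$ with $\lambda\ne I$, $\lambda^*=\lambda$ and*

$$\lambda=I+\frac{h(\tau)}{D^2}\,U,$$

*where $U$ has entries in $R$.*

*Proof.* Put $v=My\in E^N$. Then

$$|v|^2=\tau(1-\tau),\qquad v^*=v,\qquad Dv\in R^N.$$

Multiplying $h$ by a nonzero rational number does not change the statement, so assume $|h|\le1$ on $[0,1]$. The polynomial $\delta=T(1-T)h^2$ is at most $1/4$ on $[0,1]$ and at most $0$ outside it. So $1-\delta$ is positive on all of $\mathbb R$. Define

$$f=(1-2\delta(\tau))\,e+2h(\tau)\,C_{1-\delta}(\tau)\,v.$$

The two summands are orthogonal. Writing $\delta$ for $\delta(\tau)$, we get

$$|f|^2=(1-2\delta)^2+4\delta(1-\delta)=1.$$

Moreover $f^*=f$, the vector $f$ is not a multiple of $e$, and $f=e+h(\tau)w/D$ with $w\in R^{N+1}$.

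Take $\lambda=\rho_f\rho_e$. Then $\lambda\neq I$ and $\lambda^*=\lambda$. Finally,

$$\lambda-I=-2(ff^{\mathsf T}-ee^{\mathsf T})\rho_e=-\frac{2h(\tau)}{D^2}\Big(D(ew^{\mathsf T}+we^{\mathsf T})+h(\tau)ww^{\mathsf T}\Big)\rho_e.$$

This has the required form. ∎

**Proof of Proposition 5.** Take $\gamma$ from Lemma 8. For a large enough integer $j$, we can write

$$\gamma=I+\frac{D^4}{\psi}V,\qquad\psi=(\tau(1+\tau))^j,$$

where $V$ has entries in $K[x]$.

Take $\lambda$ from Lemma 9 with $h=(T(1+T))^{2j}$, so that $h(\tau)=\psi^2$. Conjugation by $G(\mathbb Q)$ preserves the properties of $\lambda$ listed in that lemma. By Lemma 6(c), we may therefore assume that $\lambda$ does not commute with $\gamma^{-1}\gamma^*$.

Lemma 6(b), with $\phi=D^2$, shows that $g=[\lambda,\gamma]$ lies in $G(R)$. We have $g^*=[\lambda,\gamma^*]$. The equality $g=g^*$ would give

$$\gamma\lambda^{-1}\gamma^{-1}=\gamma^*\lambda^{-1}(\gamma^*)^{-1},$$

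which says that $\lambda$ commutes with $\gamma^{-1}\gamma^*$. Hence $g\ne g^*$. ∎

## 3. Existence of nonconstant maps

**Proof of Theorem 1.** Necessity is Wood's theorem. For sufficiency, put $N=\nu(n)$, so that $N\le n\le2N-1$. Since $S^N\subset S^m$, it is enough to treat $m=N$.

For $N=1$, use the identity. For $N=2$ or $4$, use the complex or quaternionic Hopf map

$$(x,y)\mapsto(|x|^2-|y|^2,\ 2xy),$$

restricted to the sphere in the first $n+1$ coordinates.

For $N\ge8$, apply Proposition 5 with $K=\mathbb Q$. Some column of $g$ is a polynomial map $f:S^{2N-1}\to S^N$ with rational coefficients and $f^*\ne f$. Rational points are dense in the sphere, so $f(p)\ne f(-p)$ for some rational point $p$. After a rational orthogonal change of coordinates, we may assume $p=(1,0,\dots,0)$. The restriction of $f$ to the sphere in the first $n+1$ coordinates is then nonconstant. ∎

**Proof of Theorem 2.** Let $\varphi$ be the sum of $m+1$ squares. It is isotropic over $k$ exactly when $s(k)\le m$. Condition (2) says that $\varphi$ is isotropic over the function field $k(Q_n^\infty)$.

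(1)⇒(2). The projective closure of $S^n_k$ is smooth and geometrically integral, and its boundary $Q^\infty_n$ is a prime divisor. If $f=(f_0,\dots,f_m)$ is nonconstant, some coordinate has a pole along this divisor. Choose $f_i$ with a pole of maximal order. Reducing the identity $\sum_j(f_j/f_i)^2=f_i^{-2}$ along the divisor gives a nontrivial zero of $\varphi$ over $k(Q_n^\infty)$.

(2)⇒(3). We use Hoffmann's separation theorem [H, Theorem 1]: an anisotropic form of dimension at most $2^a$ remains anisotropic over the function field of a nondegenerate form of dimension greater than $2^a$. (If the second form is isotropic, its function field is purely transcendental and this is immediate.) If (3) fails, then $\varphi$ is anisotropic and $m+1\le\nu(n)<n+1$. So (2) fails.

(3)⇒(1). Suppose first that $s(k)\le m$. In suitable coordinates, $S^m_k$ has the equation $X_0X_1+\sum_{i=2}^m a_iX_i^2=1$. The formula

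$$x\mapsto(1,\ 1-a_2x_0^2,\ x_0,\ 0,\dots,0)$$

defines a nonconstant morphism.

Otherwise $s(k)>m\ge2$ and $m\ge\nu(n)$. Fields of odd characteristic have level at most $2$, so $k\supset\mathbb Q$. Extend scalars in Theorem 1. ∎

## 4. Maps of even degree

**Proof of Theorem 3.** Let $n$ be even and put $j=|d|-1$, a positive odd integer. Identify $\mathbb R^n$ with $\mathbb C^{n/2}$, keeping $\langle\,,\rangle$ for the real inner product. Write points of $S^n$ as $p=(z,t)\in\mathbb R^n\times\mathbb R$. In this section $e=(0,1)$ is the north pole.

We construct a map of the form $\Phi(p)=a(t)p+V(p)$, where $V$ is a polynomial tangent vector field with $|V|^2=1-a(t)^2$.

*Step 1: the equator.* Since $n-1$ is odd, Wood's construction [W, Theorem 1] gives a homogeneous polynomial map $P:\mathbb R^n\to\mathbb R^n$ of algebraic degree $j$, with $|P(z)|=|z|^j$, whose restriction to $S^{n-1}$ has Brouwer degree $-j$. Explicitly, for $z=(u,\xi)\in\mathbb R\times\mathbb R^{n-1}$,

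$$P(z)=\Big(\operatorname{Re}(u+i|\xi|)^j,\ -\frac{\operatorname{Im}(u+i|\xi|)^j}{|\xi|}\,\xi\Big).$$

*Step 2: the length.* Define

$$a(t)=-1+c_0\int_{-1}^t(1-u)^{j-1}(1+u)^{j+1}\,du,$$

with $c_0>0$ chosen so that $a(1)=1$. This polynomial has degree $2j+1$. It is strictly increasing on $\mathbb R$, because both exponents are even. Consequently

$$1-a=(1-t)^j\,r_1(t),\qquad 1+a=(1+t)^{j+2}\,r_2(t),$$

where $r_1$ and $r_2$ are positive on $\mathbb R$. Their product has degree $2j$. So there is $c\in\mathbb C[t]$ of degree $j$, without real zeros, such that $r_1r_2=|c|^2$ on $\mathbb R$. Thus

$$1-a(t)^2=(1+t)^2(1-t^2)^j\,|c(t)|^2.\tag{2}$$

*Step 3: the vector field.* Put $W=c(t)P(z)\in\mathbb R^n\times\{0\}$ and

$$V=(1+t)W-\langle z,W\rangle\,(p+e).$$

On the sphere we have

$$\langle p,p+e\rangle=1+t,\qquad |p+e|^2=2(1+t),\qquad\langle W,p+e\rangle=\langle W,p\rangle=\langle W,z\rangle.$$

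These identities give $\langle V,p\rangle=0$ and $|V|^2=(1+t)^2|W|^2$. By (2), $|V|^2=1-a(t)^2$. Therefore

$$\Phi(p)=a(t)\,p+V(p)$$

is a polynomial map $S^n\to S^n$. Its algebraic degree is at most $2j+2=2|d|$.

*Step 4: the Brouwer degree.* Since $\langle\Phi(p),p\rangle=a(t)$, the only fixed point of $\Phi$ is $e$. Use $z$ as a coordinate near $e$, and let $\operatorname{pr}$ be the projection to $\mathbb R^n$. Near $e$ we have $1-t=O(|z|^2)$ and $1-a=O(|z|^{2j})$. Hence

$$z-\operatorname{pr}\Phi=(1-a)z-(1+t)W+\langle z,W\rangle z=-2c(1)P(z)+O(|z|^{j+2}).$$

The leading term has norm $2|c(1)||z|^j$, so it dominates the error on small spheres. Multiplication by the nonzero complex number $-2c(1)$ preserves orientation. The fixed point index is therefore $-j$.

As $n$ is even, the Lefschetz–Hopf formula gives $1+\deg\Phi=-j$. So $\deg\Phi=-|d|$, and composing with a reflection gives degree $|d|$.

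The last assertion of the theorem follows by adding the constant maps and the maps of Wood and Turiel. ∎

**Example.** On $S^2=\{(z,t)\in\mathbb C\times\mathbb R:|z|^2+t^2=1\}$, put

$$a=\frac{(1+t)^3}{4}-1,\qquad W=\frac{(t+2+i\sqrt3)\,\bar z}{4},\qquad b=\operatorname{Re}(\bar zW).$$

The case $j=1$, followed by the reflection in the last coordinate, shows that

$$(z,t)\longmapsto\big((a-b)z+(1+t)W,\ \ (1+t)b-at\big)$$

is a quartic polynomial map $S^2\to S^2$ of Brouwer degree $2$.

## 5. Approximation

**Proof of Theorem 4.** Uniformly close maps to a sphere are homotopic, which gives one implication.

For the other, fix an integer $l\ge0$. It suffices to show that a $C^l$ map homotopic to a polynomial map is a $C^l$ limit of polynomial maps.

Let $\mathcal A$ be the Banach algebra $C^l(S^n,\mathbb R)$, and let $\mathfrak h=\mathfrak{so}(m+1)$. Let $\Gamma$ be the closure of the group of polynomial maps in $C^l(S^n,SO(m+1))$. Define

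$$\mathfrak L=\{X\in\mathcal A\otimes\mathfrak h:\ \exp(uX)\in\Gamma\text{ for all }u\in\mathbb R\}.$$

We first show that $\mathfrak L=\mathcal A\otimes\mathfrak h$.

*Step 1: $\mathfrak L=\mathcal B\otimes\mathfrak h$ for a closed subalgebra $\mathcal B\subset\mathcal A$.* The set $\mathfrak L$ is closed. It is a Lie subalgebra by the formulas

$$e^{X+Y}=\lim_{j\to\infty}\big(e^{X/j}e^{Y/j}\big)^j,\qquad e^{XY-YX}=\lim_{j\to\infty}\big[e^{X/j},e^{Y/j}\big]^{j^2},$$

which hold in any unital Banach algebra. It contains the constants $\mathfrak h$. It is stable under precomposition with $O(n+1)$, and under conjugation by any polynomial map $S^n\to O(m+1)$.

The representation $\mathfrak h=\Lambda^2\mathbb R^{m+1}$ of $O(m+1)$ is absolutely irreducible. Indeed, the coordinate lines $e_i\wedge e_j$ carry distinct characters of the diagonal subgroup, and permutation matrices permute them transitively. By Burnside's theorem, the constant conjugations span $\operatorname{End}(\mathfrak h)$.

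So $\mathfrak L$ is stable under $1\otimes\operatorname{End}(\mathfrak h)$. It follows that $\mathfrak L=\mathcal B\otimes\mathfrak h$ for a closed $O(n+1)$-invariant subspace $\mathcal B\subset\mathcal A$ containing $1$. Since $m\ge2$, the Lie algebra $\mathfrak h$ is not abelian. The bracket of $b\otimes X$ and $b'\otimes Y$ is $bb'\otimes(XY-YX)$, so $\mathcal B$ is a subalgebra.

*Step 2: $\mathcal B$ contains a function that is not even.* Apply Proposition 5 with $K=\mathbb R$ and $N=\nu(n)$, and restrict to a suitable great $n$-sphere. We obtain a polynomial map

$$g:S^n\to SO(N+1)\subset SO(m+1)$$

with $g(p)\ne g(-p)$ for some $p$. The adjoint representation of $SO(N+1)$ is faithful. So for some constant $X\in\mathfrak{so}(N+1)$, the element $gXg^{-1}$ of $\mathfrak L$ takes different values at $p$ and $-p$. One of its entries is the required function.

*Step 3: $\mathcal B$ separates points.* Write $p\sim p'$ if all functions in $\mathcal B$ agree at $p$ and $p'$. This equivalence relation is $O(n+1)$-invariant. If one antipodal pair were equivalent, all would be, contrary to Step 2.

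Suppose two points at distance $\theta\in(0,\pi)$ are equivalent. Then all pairs at distance $\theta$ are equivalent. Since $n\ge2$, any two sufficiently close points lie at distance $\theta$ from a common third point. The equivalence classes are therefore open, and by connectedness there is only one. This again contradicts Step 2.

*Step 4: $\mathcal B=\mathcal A$.* By the Stone–Weierstrass theorem, $\mathcal B$ is uniformly dense in $C^0(S^n)$. The $L^2$-orthogonal projection onto the linear functions is given by

$$\Pi b=(n+1)\int_{O(n+1)}\operatorname{tr}(c)\,(b\circ c)\,dc,$$

where $dc$ is the Haar probability measure. For $b\in\mathcal A$ the integral converges in $\mathcal A$, so $\Pi(\mathcal B)\subset\mathcal B$.

By uniform density, $\Pi(\mathcal B)$ is dense in the finite-dimensional space of linear functions, and hence equals it. Thus $\mathcal B$ contains all polynomials. These are dense in $\mathcal A$, so $\mathcal B=\mathcal A$.

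*Step 5: conclusion.* Let $f$ be a $C^l$ map homotopic to a polynomial map $f_0$. Subdividing the homotopy and smoothing the intermediate maps, we find $C^l$ maps $f_0,f_1,\dots,f_r=f$ such that $f_i$ and $f_{i+1}$ are nowhere antipodal. Define $\theta_i\in[0,\pi)$ by $\cos\theta_i=\langle f_i,f_{i+1}\rangle$, and put

$$X_i=\frac{\theta_i}{\sin\theta_i}\big(f_{i+1}f_i^{\mathsf T}-f_if_{i+1}^{\mathsf T}\big).$$

The function $\theta/\sin\theta$ is a smooth function of $\cos\theta\in(-1,1]$. Hence $X_i\in\mathcal A\otimes\mathfrak h=\mathfrak L$, and $f_{i+1}=\exp(X_i)f_i$.

It follows that $f=gf_0$ for some $g\in\Gamma$. If $g_j$ are polynomial maps converging to $g$, then the polynomial maps $g_jf_0:S^n\to S^m$ converge to $f$ in $C^l$.

Finally, every map $S^n\to S^m$ is homotopic to a constant when $m>n$, and to a polynomial map when $m=n$ by Theorem 3. This proves the density statement. ∎
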